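\documentclass[reqno]{amsart}
\usepackage{amsmath, amssymb, amsfonts}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}

\theoremstyle{remark}
\newtheorem{remark}{Remark}
\theoremstyle{definition}
\newtheorem{define}{Definition}
\newtheorem{example}{Example}
\newtheorem*{problem}{Problem}
\newtheorem{claim}{Claim}
\newcommand{\CC}{\mathbb C}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Fix}{\mathrm{Fix}}
\newcommand{\Per}{\mathrm{Per}}

\begin{document}

\title[Local biholomorphisms with finite orbits]{On the existence of curves of fixed points for local biholomorphisms with finite orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, in every dimension, a germ of biholomorphism with finite orbits has an iterate which fixes an analytic curve pointwise. We extend this to finitely generated groups of germs. It follows that a holomorphic foliation with closed leaves, of any codimension, has no isolated compact leaf.
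\end{abstract}
\maketitle

\section{Introduction}

Let $\Diff(\CC^n,0)$ be the group of germs of biholomorphisms of $\CC^n$ fixing the origin. Represent $F\in\Diff(\CC^n,0)$ by an injective holomorphic map on an open neighborhood $U$ of $0$. The \emph{orbit} of $x\in U$ is the longest sequence $(x_j)_{j\in I}$ of points of $U$, indexed by an interval $I\subset\mathbb Z$ containing $0$, such that
$$
x_0=x,\qquad x_{j+1}=F(x_j).
$$
The point $x$ is \emph{trapped} if $I$ is infinite, and \emph{periodic} if $x_m=x$ for some $m\geq 1$. The germ $F$ has \emph{finite orbits} if $U$ can be chosen so that each orbit takes only finitely many values. Since $F$ is injective, this means that every trapped point is periodic.

More generally, let $G\subset\Diff(\CC^n,0)$ be generated by $g_1,\ldots,g_r$, all represented by injective holomorphic maps on $U$. Its orbits are the classes of the equivalence relation on $U$ generated by $x\sim g_i(x)$ whenever $x,g_i(x)\in U$. The group has \emph{finite orbits} if all these classes are finite for some choice of $U$.

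The notion comes from foliation theory: if the leaves of a holomorphic foliation are closed, then its holonomy has finite orbits. For $n=1$, Mattei and Moussu \cite{MM} showed that a germ with finite orbits has finite order. This is the dynamical step in their topological criterion for the existence of holomorphic first integrals. For $n\geq 2$ the same statement is false, as the map $(x,y)\mapsto(x,y+x)$ shows, and one has to look for the right substitute. On the algebraic side, Rebelo and Reis \cite{RR} for $n=2$, and Rib\'on \cite{Rib} for all $n$, proved that a group with finite orbits is virtually solvable.

On the geometric side, the natural substitute is finite order along a curve. For $n=2$ and $F$ tangent to the identity, this follows from Abate's theorem on parabolic curves \cite{Ab}; see also the survey \cite{LH}. Lisboa and Rib\'on \cite{LR} then treated all linear parts. Their \emph{fixed point curve theorem} says that if $F\in\Diff(\CC^2,0)$ has finite orbits, then some iterate of $F$ fixes pointwise a curve through the origin. In particular one eigenvalue of $DF(0)$ is a root of unity, and they showed that the other need not be. To our knowledge, both conclusions have remained open for $n\geq3$. We consider the question for groups as well.

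\begin{problem}
Let $n$ be arbitrary, and let $G\subset\Diff(\CC^n,0)$ be a cyclic, or more generally a finitely generated, group with finite orbits. Must a subgroup of finite index of $G$ fix pointwise an analytic curve through the origin?
\end{problem}

We answer this affirmatively (Theorems \ref{T1} and \ref{T2}), with no assumption on the linear parts. As an application we obtain a form of Reeb stability for holomorphic foliations with closed leaves (Corollary \ref{C1}).

Section \ref{S2} contains the statements. Section \ref{S3} produces a continuum of trapped points, which is used in Section \ref{S4} to prove Theorem \ref{T1}. The examples of Section \ref{S5} show that the results are sharp. Groups and foliations are treated in Section \ref{S6}. Two classical lemmas are proved, in the form we need, in Appendix A.

\section{Main results}\label{S2}

For $F\in\Diff(\CC^n,0)$, let $\Fix(F)$ be the germ at $0$ of the set of fixed points of $F$. A decreasing sequence of germs of analytic sets is stationary. Hence, for any subgroup $H\subset\Diff(\CC^n,0)$, there is a smallest germ among the finite intersections $\Fix(h_1)\cap\cdots\cap\Fix(h_k)$ with $h_i\in H$. We call it $\Fix(H)$. A germ $Y$ of analytic set at $0$ is \emph{$F$-invariant} if $F(Y)=Y$. It may be singular or reducible.

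For a single germ we need somewhat less than finite orbits.

\begin{define}
A germ $F\in\Diff(\CC^n,0)$ satisfies \emph{condition $(\mathrm C)$} if, for some choice of $U$, at most countably many trapped points are non-periodic.
\end{define}

\begin{theorem}\label{T1}
Let $F\in\Diff(\CC^n,0)$ have finite orbits or, more generally, satisfy condition $(\mathrm C)$. Let $m_0$ be the least common multiple of the orders of those eigenvalues of $DF(0)$ that are roots of unity, with $m_0=1$ if there are none. Then
$$
\dim\big(Y\cap\Fix(F^{m_0})\big)\geq 1
$$
for every $F$-invariant germ $Y$ of analytic set with $\dim Y\geq1$. In particular:
\begin{itemize}
\item[(i)] $F^{m_0}$ fixes pointwise an analytic curve through the origin;
\item[(ii)] at least one eigenvalue of $DF(0)$ is a root of unity.
\end{itemize}
\end{theorem}

\begin{remark}
Theorem \ref{T1} is also an existence theorem for orbits of arbitrary germs. Suppose that $0$ is an isolated fixed point of every iterate of $F$, as happens when no eigenvalue is a root of unity. Then every neighborhood of $0$ contains the whole forward or the whole backward orbit of uncountably many non-periodic points. No small divisor condition is involved, and $DF(0)$ need not be diagonalizable.
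\end{remark}

\begin{remark}
The plan of combining a continuum of trapped points with Sierpi\'nski's theorem is that of the two-dimensional proof in \cite{LR}. To carry it out, one must exclude chains of intersecting varieties of periodic points whose periods tend to infinity. For $n\geq3$ these varieties may have different dimensions, and they may meet at points where several eigenvalues are roots of unity. Claims \ref{c2}--\ref{c4} handle all such configurations at once, without a local classification or a reduction of singularities.
\end{remark}

Because $Y$ is allowed to be singular, Theorem \ref{T1} can be applied repeatedly, to one element of a group after another. This leads to the second result.

\begin{theorem}\label{T2}
Let $G\subset\Diff(\CC^n,0)$ be a finitely generated group with finite orbits. Then $G$ has a subgroup $G_0$ of finite index such that
$$
\dim\big(Y\cap\Fix(G_0)\big)\geq1
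$$
for every $G_0$-invariant germ $Y$ of analytic set with $\dim Y\geq1$. In particular, there is an analytic curve through the origin which every element of $G_0$ fixes pointwise.
\end{theorem}

For $n=1$ this says that $G$ is finite, which is the theorem of Mattei and Moussu. For foliations it has the following meaning.

\begin{corollary}\label{C1}
Let $\mathcal F$ be a nonsingular holomorphic foliation of codimension $n\geq1$ on a complex manifold $X$, and suppose that every leaf is a closed subset of $X$. Let $L$ be a compact leaf and let $\Sigma$ be a holomorphic transversal at $p\in L$. Then there exist an analytic curve $C\subset\Sigma$ through $p$, a finite connected covering $\pi\colon L'\to L$, and a continuous map $\Theta\colon L'\times C\to X$ such that:
\begin{itemize}
\item[(i)] $\Theta(\cdot,p)=\pi$;
\item[(ii)] for each $y\in C$, the map $\Theta(\cdot,y)$ is a covering of the leaf through $y$.
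\end{itemize}
In particular, every neighborhood of $L$ contains uncountably many compact leaves.
\end{corollary}

\begin{remark}
The manifold $X$ is not assumed to be compact or K\"ahler, so it may be replaced by any neighborhood of $L$. Thus, if a compact leaf is isolated among the compact leaves, then the restriction of the foliation to each neighborhood of it has a non-closed leaf.
\end{remark}

\begin{remark}[Conventions]
A \emph{continuum} is a nonempty compact connected set. Manifolds are second countable. We call an invertible matrix \emph{neat} if none of its eigenvalues is a root of unity different from $1$; this is weaker than the meaning of the word in the theory of arithmetic groups. We use freely that an analytic set is locally path connected and has at most countably many connected components.
\end{remark}

\section{A continuum of trapped points}\label{S3}

The construction in this section is due to Birkhoff \cite{Bir} for surface maps. It works without change inside an invariant analytic set.

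\begin{lemma}\label{L1}
Let $F\in\Diff(\CC^n,0)$ be represented on $U$, and let $Y$ be an $F$-invariant germ with $\dim Y\geq1$. For every sufficiently small open ball $B$ centered at $0$, there is a continuum $K\subset Y\cap\overline B$ with $0\in K$ and $K\neq\{0\}$ which has one of the following properties:
\begin{itemize}
\item[(a)] for each $x\in K$, the points $x_j$ are defined and lie in $\overline B$ for all $j\geq0$;
\item[(b)] for each $x\in K$, the points $x_j$ are defined and lie in $\overline B$ for all $j\leq0$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix a representative of $Y$. Take $B$ so small that $\overline B\subset U$, that $Y\cap\overline B$ is compact, and that $F(Y\cap\overline B)\subset Y$.

Suppose first that $0$ has a neighborhood in $Y$ whose forward iterates all stay in $B$. Since $\dim Y\geq1$, this neighborhood contains a nonconstant path starting at $0$. Its image satisfies (a).

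Otherwise there are points $y_\nu\in Y$, tending to $0$, whose forward iterates leave $B$. Join $0$ to $y_\nu$ by a path $\gamma_\nu$ in $Y\cap B$ whose diameter tends to $0$. Let $N_\nu$ be the least positive integer such that $F^{N_\nu}\circ\gamma_\nu$ is not contained in $B$. Since $F$ is continuous and fixes $0$, we have $N_\nu\to\infty$.

Let $K_\nu$ be the image of the path $F^{N_\nu}\circ\gamma_\nu$, stopped when it first reaches $\partial B$. This is a continuum in $Y\cap\overline B$ which contains $0$ and meets $\partial B$. Each of its points has $N_\nu$ successive preimages in $B$. A subsequence of $(K_\nu)$ converges in the Hausdorff metric to a continuum $K\subset Y\cap\overline B$, which contains $0$ and meets $\partial B$. For fixed $N$, the points of $\overline B$ having $N$ successive preimages in $\overline B$ form a compact set. This set contains $K_\nu$ for large $\nu$, so it contains $K$. Hence (b) holds.
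\end{proof}

\section{Proof of Theorem \ref{T1}}\label{S4}

Fix a neighborhood $U$ as in condition $(\mathrm C)$. For $m\geq1$ set
\begin{equation*}
\begin{split}
U_m&=\{x\in U\colon F(x),\ldots,F^{m-1}(x)\in U\},\\
\Per_m&=\{x\in U_m\colon F^m(x)=x\}.
\end{split}
\end{equation*}
The set $U_m$ is open, the map $F^m$ is holomorphic and injective on it, and $\Per_m$ is an analytic subset of $U_m$. For every $k\geq1$,
\begin{equation}\label{e1}
\Per_m\subset\Per_{km}\subset U_m .
\end{equation}
In particular $\Per_m$ is closed in $\Per_{km}$.

The proof consists of five claims. The first four partition the periodic points into countably many connected analytic sets. The last shows that the continuum of Lemma \ref{L1} lies in one of them.

\begin{claim}\label{c1}
If $q\in\Per_m$, then all eigenvalues of $DF^m(q)$ have modulus $1$.
\end{claim}

\begin{proof}[Proof of the claim]
We use the following consequence of the strong stable manifold theorem \cite[Theorem III.7]{Shub}. Let a smooth local diffeomorphism $f$ fix $q$, and let $Df(q)$ have an eigenvalue of modulus less than $1$. Then each neighborhood $W$ of $q$ contains an embedded disc of positive dimension through $q$ whose points stay in $W$, and converge to $q$, under forward iteration.

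Suppose that $DF^m(q)$ has such an eigenvalue. Apply this statement with $f=F^m$ and $W=U_m$. Every point of the disc is trapped, and none of them except $q$ is periodic. This contradicts $(\mathrm C)$. An eigenvalue of modulus greater than $1$ is excluded in the same way, using the local inverse of $F^m$.
\end{proof}

\begin{claim}\label{c2}
The characteristic polynomial of $DF^m(q)$ is constant as $q$ ranges over a connected component of $\Per_m$.
\end{claim}

\begin{proof}[Proof of the claim]
The matrix $DF^m(x)$ is invertible for $x\in U_m$. Hence
$$
\tau_k(x)=\operatorname{tr}\big((DF^m(x))^k\big)
$$
is holomorphic on $U_m$ for each $k\in\mathbb Z$. By Claim \ref{c1},
\begin{equation}\label{e2}
\tau_{-k}=\overline{\tau_k}\qquad\text{on }\Per_m .
\end{equation}
The regular part of an irreducible component of $\Per_m$ is a connected complex manifold. On it both $\tau_k$ and $\overline{\tau_k}$ are holomorphic, by \eqref{e2}, so $\tau_k$ is constant there. By continuity, $\tau_k$ is constant on the whole irreducible component. The irreducible components form a locally finite family of closed sets, so $\tau_k$ is locally constant on $\Per_m$. Finally, $\tau_1,\ldots,\tau_n$ determine the characteristic polynomial by Newton's identities.
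\end{proof}

We call a set $Z\subset U$ a \emph{neat component} if, for some $m$, it is a connected component of $\Per_m$ and $DF^m(q)$ is neat for all $q\in Z$. By Claim \ref{c2}, it is enough to check neatness at one point of $Z$.

\begin{claim}\label{c3}
A neat component $Z$ of $\Per_m$ is a connected component of $\Per_{km}$ for every $k\geq1$.
\end{claim}

\begin{proof}[Proof of the claim]
The set $Z$ is closed in $\Per_m$, hence closed in $\Per_{km}$ by \eqref{e1}. Let $q\in Z$. Since $DF^m(q)$ is neat, Lemma \ref{A1} of Appendix A shows that $\Per_{km}$ and $\Per_m$ coincide near $q$. As $\Per_m$ is locally connected, $Z$ contains a neighborhood of $q$ in $\Per_m$. Thus $Z$ is also open in $\Per_{km}$. Being connected, it is a connected component of $\Per_{km}$.
\end{proof}

\begin{claim}\label{c4}
The neat components form a partition of the set of periodic points into at most countably many sets.
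\end{claim}

\begin{proof}[Proof of the claim]
Let $q\in\Per_m$. Choose a common multiple $k\geq1$ of the orders of the roots of unity among the eigenvalues of $DF^m(q)$. Then $DF^{km}(q)=(DF^m(q))^k$ is neat. Hence the connected component of $\Per_{km}$ containing $q$ is a neat component.

Next, let $Z$ and $Z'$ be neat components of $\Per_m$ and $\Per_{m'}$. By Claim \ref{c3} both are connected components of $\Per_{mm'}$, so they are equal or disjoint. Countability follows because each $\Per_m$ has at most countably many connected components.
\end{proof}

Let $Z_0$ be the connected component of $\Per_{m_0}$ containing $0$. By the choice of $m_0$, it is a neat component. Let $B$ and $K$ be given by Lemma \ref{L1}, with $\overline B\subset U$.

\begin{claim}\label{c5}
We have $K\subset Z_0$.
\end{claim}

\begin{proof}[Proof of the claim]
We first check that $K\cap Z$ is closed for each neat component $Z$, say of $\Per_m$. Let $q_\nu\in K\cap Z$ converge to $q\in K$. Each $q_\nu$ is periodic and has a half-orbit in $\overline B$, so its whole orbit lies in $\overline B$. By continuity, $q,F(q),\ldots,F^{m-1}(q)$ lie in $\overline B\subset U$, and $F^m(q)=q$. Thus $q\in\Per_m$. Since $Z$ is closed in $\Per_m$, we get $q\in Z$.

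All points of $K$ are trapped, so at most countably many of them are non-periodic. Consider the sets $K\cap Z$, together with the one-point sets formed by these non-periodic points. By Claim \ref{c4}, this is a countable family of pairwise disjoint closed sets covering $K$.

Sierpi\'nski's theorem (\cite{Sier}, \cite[Theorem 6.1.27]{Eng}) states that if a continuum is covered by countably many pairwise disjoint closed subsets, then only one of them is nonempty. Since $0\in K\cap Z_0$, we conclude that $K=K\cap Z_0$.
\end{proof}

The continuum $K$ contains $0$ and is not a point, so $0$ is not isolated in $K$. By Claim \ref{c5}, it is not isolated in the analytic set $Y\cap\Per_{m_0}$. Therefore $\dim(Y\cap\Fix(F^{m_0}))\geq1$.

Taking $Y=(\CC^n,0)$ gives (i), because a germ of positive dimension contains a germ of curve. By (i) and the inverse function theorem, $DF^{m_0}(0)-I$ is not invertible. This gives (ii). \hfill$\Box$

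\section{Examples of germs with finite orbits}\label{S5}

The following examples show that the conclusions of Section \ref{S2} cannot be strengthened. The first concerns the dimension of the fixed set.

\begin{example}\label{E1}
Let $F$ be the linear map of $\CC^n$ given by a single Jordan block with eigenvalue $1$. For each $x$, the sequence $F^j(x)$ is polynomial in $j\in\mathbb Z$. It is therefore constant or tends to infinity as $j\to\pm\infty$. So $F$ has finite orbits, and $\Fix(F^m)$ is the same line for all $m\geq1$.

The quotient of $\CC^*\times\CC^n$ by $(\zeta,x)\mapsto(2\zeta,F(x))$ is foliated by the images of the curves $\CC^*\times\{x\}$. All leaves are closed, and the compact ones are parametrized by that line. Thus a one-parameter family is the most that Corollary \ref{C1} can provide.
\end{example}

The second example concerns the eigenvalues. It iterates the small divisor construction used for $n=2$ in \cite{LR}.

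\begin{example}\label{E2}
Let $n\geq3$, and let $\lambda_1$ be \emph{any} number of modulus $1$ which is not a root of unity. We construct a germ with finite orbits which has $\lambda_1$ as an eigenvalue and has exactly one root of unity among its $n$ eigenvalues.

For $\lambda$ in the unit circle $S^1$, put
$$
E(\lambda)=\big\{\mu\in S^1\colon |\lambda^p-\mu|<(p!)^{-2}\text{ for infinitely many }p\geq1\big\}.
$$
If $\lambda$ is not a root of unity, then every tail of the sequence $(\lambda^p)$ is dense in $S^1$, so $E(\lambda)$ is a dense $G_\delta$ set. The set $\{\lambda\colon 1\in E(\lambda)\}$ is also a dense $G_\delta$ set, since it is a $G_\delta$ set containing the roots of unity. By Baire's theorem we can choose successively $\lambda_2,\ldots,\lambda_{n-1}\in S^1$, none of them a root of unity, such that, with $\lambda_n=1$,
$$
\lambda_{i+1}\in E(\lambda_i),\qquad 1\leq i\leq n-1 .
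$$
Put $a(t)=e^t-1-t$, and define an automorphism of $\CC^n$ by
$$
F(z)=\big(\lambda_1z_1,\ \lambda_2z_2+a(z_1),\ \ldots,\ \lambda_nz_n+a(z_{n-1})\big).
$$

The points of the $z_n$-axis are fixed. Let $z$ be any other point, and let $i<n$ be the first index with $z_i\neq0$. The $i$-th coordinate of $F^j(z)$ is $\lambda_i^jz_i$ for all $j\in\mathbb Z$. The next coordinate, which we call $w_j$, satisfies
\begin{equation}\label{e3}
w_{j+1}-\lambda_{i+1}w_j=a(\lambda_i^jz_i).
\end{equation}
Suppose that $|w_j|\leq M$ for all $j\geq0$. Fix $p\geq2$, multiply \eqref{e3} by $\lambda_i^{-jp}$, and average over $0\leq j<N$. Since $\lambda_i$ is not a root of unity, the right side tends to $z_i^p/p!$ as $N\to\infty$. The left side equals
$$
(\lambda_i^p-\lambda_{i+1})\,\frac1N\sum_{j=0}^{N-1}\lambda_i^{-jp}w_j+O(1/N).
$$
Hence $|z_i|^p/p!\leq M|\lambda_i^p-\lambda_{i+1}|$. It follows that $p!\,|z_i|^p\leq M$ for infinitely many $p$, which is impossible. Averaging over $-N\leq j<0$ shows in the same way that $(w_j)_{j\leq0}$ is unbounded.

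So in any bounded neighborhood of $0$ the only trapped points are fixed points, and $F$ has finite orbits. Its eigenvalues are $\lambda_1,\ldots,\lambda_{n-1},1$.
\end{example}

\begin{example}\label{E3}
In Theorem \ref{T2} it is not enough that the generators have finite orbits. The maps $(x,y)\mapsto(x+y,y)$ and $(x,y)\mapsto(x,x+y)$ have finite orbits. A subgroup of finite index of the group they generate contains a positive power of each, so it fixes only the origin.
\end{example}

\section{Proof of Theorem \ref{T2}}\label{S6}

We first treat solvable groups, then deduce Theorem \ref{T2}, and finally apply it to holonomy groups.

\subsection{Two lemmas}\label{S6.1}

Rib\'on \cite{Rib} proved that a subgroup of $\Diff(\CC^n,0)$ which is not virtually solvable has a recurrent orbit, that is, an orbit contained in its own set of accumulation points, however the representatives of the germs are chosen. Such an orbit is infinite. We use only the following consequence, which for $n=2$ is due to Rebelo and Reis \cite{RR}.

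\begin{lemma}[\cite{Rib}]\label{L2}
A finitely generated subgroup of $\Diff(\CC^n,0)$ with finite orbits has a solvable subgroup of finite index.
\end{lemma}

The next lemma follows the pattern of the Borel fixed point theorem. It does not require finite generation.

\begin{lemma}\label{L3}
Let $H\subset\Diff(\CC^n,0)$ be a solvable group. Suppose that each $h\in H$ satisfies condition $(\mathrm C)$ and that each $Dh(0)$ is neat. Then $\dim(Y\cap\Fix(H))\geq1$ for every $H$-invariant germ $Y$ with $\dim Y\geq1$.
\end{lemma}

\begin{proof}
We use induction on the derived length of $H$. There is nothing to prove for the trivial group. Let $H_0=[H,H]$, and choose $h_1,\ldots,h_k\in H$ with
$$
\Fix(H)=\Fix(h_1)\cap\cdots\cap\Fix(h_k).
$$
For $0\leq i\leq k$, let $H_i$ be the group generated by $H_0$ and $h_1,\ldots,h_i$, and put $Y_i=Y\cap\Fix(H_i)$.

Each $H_i$ contains the commutator subgroup, so it is normal in $H$. Since $g(\Fix(h))=\Fix(ghg^{-1})$, each $Y_i$ is $H$-invariant. Moreover,
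$$
Y_i=Y_{i-1}\cap\Fix(h_i)\quad(1\leq i\leq k),\qquad Y_k=Y\cap\Fix(H).
$$
The induction hypothesis gives $\dim Y_0\geq1$. Suppose that $\dim Y_{i-1}\geq1$, and apply Theorem \ref{T1} to $h_i$ and $Y_{i-1}$. Here $m_0=1$, because $Dh_i(0)$ is neat. We obtain $\dim Y_i\geq1$. After $k$ steps, $\dim Y_k\geq1$.
\end{proof}

\subsection{Proof of Theorem \ref{T2}}\label{S6.2}

Choose generators of $G$ and a neighborhood $U$ for which all orbits are finite. Write $g\in G$ as a word in the generators and their inverses. On a small neighborhood $U_g$ of $0$, all partial compositions of this word are defined and take values in $U$. Each orbit of $g$ in $U_g$ is then contained in an orbit of $G$ in $U$. Thus every element of $G$ has finite orbits.

By Lemma \ref{L2}, $G$ has a solvable subgroup $G_1$ of finite index. The group $\{Dg(0)\colon g\in G\}$ is finitely generated. By Lemma \ref{A2} of Appendix A, $G$ therefore has a subgroup $G_2$ of finite index whose elements have neat linear parts. The group $G_0=G_1\cap G_2$ has finite index in $G$ and satisfies the hypotheses of Lemma \ref{L3}, which gives the conclusion. \hfill$\Box$

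\subsection{Proof of Corollary \ref{C1}}\label{S6.3}

Identify $(\Sigma,p)$ with $(\CC^n,0)$. Let $\Lambda$ be a leaf meeting $\Sigma$. The set $\Lambda\cap\Sigma$ is countable and closed in $\Sigma$, so by Baire's theorem it has an isolated point. Holonomy along paths in $\Lambda$ carries this point to any other point of $\Lambda\cap\Sigma$, and it preserves $\Lambda$. Hence $\Lambda\cap\Sigma$ is discrete as well as closed. It therefore meets a compact neighborhood of $p$ in $\Sigma$ in a finite set.

The group $\pi_1(L,p)$ is finitely generated, since $L$ is compact. By the preceding paragraph, the holonomy group of $L$ has finite orbits. Theorem \ref{T2} gives a subgroup $\Gamma\subset\pi_1(L,p)$ of finite index whose holonomy fixes pointwise a germ of curve $C\subset\Sigma$. Let $\pi\colon(L',p')\to(L,p)$ be the covering associated with $\Gamma$. The manifold $L'$ is compact and connected.

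We now run the proof of Reeb's local stability theorem (see \cite{CL}) along $C$. Choose a smooth tubular retraction $r\colon W\to L$ whose fibers are transverse to $\mathcal F$, with $r^{-1}(p)\subset\Sigma$. Cover $L'$ by finitely many small connected open sets $V_i$, such that each $V_i\cap V_j$ is connected or empty and each $\pi(\overline{V_i})$ lies in a plaque. For each $i$, choose a path from $p'$ to $V_i$.

Let $y\in\Sigma$ be close to $p$, and let $L_y$ be its leaf. Project the $i$-th path to $L$, lift it through $r$ to a path in $L_y$ starting at $y$, and continue along the plaque containing its end point. This defines a local homeomorphism
$$
\Theta_i(\cdot,y)\colon V_i\to L_y,\qquad r\circ\Theta_i(\cdot,y)=\pi ,
$$
which depends continuously on $y$ and equals $\pi$ for $y=p$. On $V_i\cap V_j$ we have
$$
\Theta_j(\cdot,y)=\Theta_i\big(\cdot,h_{ij}(y)\big),
$$
where $h_{ij}$ is the holonomy of the projection of a loop in $L'$ based at $p'$, that is, of an element of $\Gamma$.

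There are finitely many maps $h_{ij}$, so all of them are the identity on a small representative of $C$. The maps $\Theta_i$ therefore glue to a continuous map $\Theta\colon L'\times C\to X$ satisfying (i). For $y\in C$, the map $\Theta(\cdot,y)$ is a local homeomorphism from the compact manifold $L'$ to the connected manifold $L_y$. It is therefore a covering, and $L_y$ is compact. This proves (ii).

By (i) and continuity, $L_y$ lies in any given neighborhood of $L$ when $y\in C$ is close enough to $p$. Each leaf contains at most countably many points of $C$, so uncountably many of these leaves are distinct. \hfill$\Box$

\section*{Appendix A}

\subsection*{A.1. Fixed points of iterates}
The following lemma is a variant of the observation of Shub and Sullivan \cite{SS}. The fixed point need not be isolated.

\begin{lemma}\label{A1}
Let $f$ be a germ of biholomorphism fixing $q\in\CC^n$, with $Df(q)$ neat. Then, for each $k\geq1$, the maps $f$ and $f^k$ have the same fixed points in some neighborhood of $q$.
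\end{lemma}

\begin{proof}
For $x$ close to $q$,
$$
f^k(x)-x=\sum_{j=0}^{k-1}\big(f^j(f(x))-f^j(x)\big)=A(x)\big(f(x)-x\big),
$$
where
$$
A(x)=\sum_{j=0}^{k-1}\int_0^1Df^j\big(x+s(f(x)-x)\big)\,ds .
$$
The eigenvalues of $A(q)$ are the numbers $1+\lambda+\cdots+\lambda^{k-1}$, where $\lambda$ runs over the eigenvalues of $Df(q)$. Such a number vanishes only if $\lambda^k=1$ and $\lambda\neq1$, which neatness excludes. Hence $A(x)$ is invertible for $x$ near $q$, and there $f^k(x)=x$ if and only if $f(x)=x$.
\end{proof}

\subsection*{A.2. Subgroups of neat matrices}
This is a well-known form of Selberg's lemma; compare \cite[Chapter VI]{Rag}.

\begin{lemma}\label{A2}
Every finitely generated group $\Gamma\subset GL_n(\CC)$ has a subgroup of finite index consisting of neat matrices.
\end{lemma}

\begin{proof}
There is a finitely generated subring $R\subset\CC$ with $\Gamma\subset GL_n(R)$. Recall that a field which is finitely generated as a ring is finite. Let $\mathfrak m_1$ be a maximal ideal of $R$, and let $p_1$ be the characteristic of $R/\mathfrak m_1$. Let $\mathfrak m_2$ be the intersection of $R$ with a maximal ideal of $R[1/p_1]$. Then $R/\mathfrak m_2$ is a finite field of characteristic $p_2\neq p_1$. The elements of $\Gamma$ congruent to $I$ modulo both $\mathfrak m_1$ and $\mathfrak m_2$ form a subgroup $\Gamma_0$ of finite index.

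Suppose that an element of $\Gamma_0$ is not neat. Replacing it by a power, we get $A\in\Gamma_0$ with an eigenvalue $\xi$ of prime order $\ell$. The ring $R[\xi]$ is integral over $R$, so for $i=1,2$ it has a prime ideal $\mathfrak M_i$ lying over $\mathfrak m_i$. The characteristic polynomial of $A$ is congruent to $(T-1)^n$ modulo $\mathfrak m_i$. Hence $\xi\equiv1$ modulo $\mathfrak M_i$, and
$$
0=1+\xi+\cdots+\xi^{\ell-1}\equiv\ell\pmod{\mathfrak M_i}.
$$
Thus $\ell=p_1$ and $\ell=p_2$, a contradiction.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ab} M. Abate, The residual index and the dynamics of holomorphic maps tangent to the identity, Duke Math. J. 107 (2001), 173--207.

\bibitem{Bir} G. D. Birkhoff, Surface transformations and their dynamical applications, Acta Math. 43 (1922), 1--119.

\bibitem{CL} C. Camacho, A. Lins Neto, Geometric theory of foliations, Birkh\"auser, Boston, 1985.

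\bibitem{Eng} R. Engelking, General topology, second edition, Heldermann, Berlin, 1989.

\bibitem{LR} L. Lisboa, J. Rib\'on, A fixed-point curve theorem for finite-orbits local diffeomorphisms, Ergodic Theory Dynam. Systems 43 (2023).

\bibitem{LH} L. L\'opez-Hernanz, Local dynamics of tangent to the identity biholomorphisms in dimension two, arXiv:2610.01520.

\bibitem{MM} J.-F. Mattei, R. Moussu, Holonomie et int\'egrales premi\`eres, Ann. Sci. \'Ecole Norm. Sup. (4) 13 (1980), 469--523.

\bibitem{Rag} M. S. Raghunathan, Discrete subgroups of Lie groups, Springer, New York, 1972.

\bibitem{RR} J. C. Rebelo, H. Reis, Discrete orbits, recurrence and solvable subgroups of $\Diff(\CC^2,0)$, J. Geom. Anal. 27 (2017), 1--55.

\bibitem{Rib} J. Rib\'on, Recurrent orbits of subgroups of local complex analytic diffeomorphisms, Math. Z. 285 (2017), 519--548.

\bibitem{Shub} M. Shub, Global stability of dynamical systems, Springer, New York, 1987.

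\bibitem{SS} M. Shub, D. Sullivan, A remark on the Lefschetz fixed point formula for differentiable maps, Topology 13 (1974), 189--191.

\bibitem{Sier} W. Sierpi\'nski, Un th\'eor\`eme sur les continus, T\^ohoku Math. J. 13 (1918), 300--303.

\end{thebibliography}
\end{document}
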